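\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathbf e}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\KL}{\mathrm{KL}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Optimal regularity for SRB measures]{Optimal Regularity for the Entropy Characterization of SRB Measures}
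\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the moduli of continuity $\omega$ for which the entropy formula characterizes the SRB measures of $C^{1+\omega}$ diffeomorphisms. In the presence of a dominated splitting, the exact condition is
$\int_0^1\omega(r)^2\log(1/r)\,dr/r<\infty$,
which is strictly weaker than the Dini condition. Whenever this integral diverges, some $C^{1+\omega}$ Anosov diffeomorphism of $\T^2$ has no SRB measure. Without domination, the exact condition is that $\omega$ be H\"older: for every other modulus we construct a measure with smooth unstable manifolds that satisfies Pesin's formula and has singular conditional measures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An invariant measure of a diffeomorphism is a Sinai--Ruelle--Bowen (SRB) measure when its conditional measures on unstable manifolds are absolutely continuous. For $C^2$ diffeomorphisms, Ledrappier--Strelcyn \cite{LS} and Ledrappier--Young \cite{LY} proved that this happens exactly when Pesin's formula holds, that is, when the entropy equals the sum of the positive Lyapunov exponents. Brown \cite{Brown} extended the result to $C^{1+\alpha}$ diffeomorphisms.

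Some regularity beyond $C^1$ is needed, as the expanding maps of G\'ora--Schmitt \cite{GS} and Quas \cite{Quas} show. Below the H\"older classes, the usual assumption on the modulus of continuity $\omega$ of the derivative is the Dini condition $\int_0^1\omega(r)\,dr/r<\infty$. It gives absolutely continuous invariant measures for expanding maps \cite{FJ} and SRB measures for hyperbolic attractors \cite{Bou}. Ding, Gan and Tong \cite{DGT} recently proved the entropy characterization for $C^{1+\mathrm{Dini}}$ diffeomorphisms with a dominated splitting. In the setting of expanding circle maps, Ounesli \cite{Oun} raised the question of whether the Dini condition is the exact cut-off, and showed that every modulus is attained by some map that does have an invariant density.

We show that the Dini condition is not the threshold for the entropy characterization, and we find the threshold both with and without domination.

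\subsection{The main theorem}

Let $f$ be a $C^1$ diffeomorphism of a closed Riemannian manifold $M$, and let $\mu$ be an ergodic invariant probability measure with Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_{\dim M}$. An invariant splitting $T_{\supp\mu}M=E\oplus F$ is \emph{dominated} if, for some $C>0$ and $\tau<1$,
\[
\|Df^n|_{E(x)}\|\,\|(Df^n|_{F(x)})^{-1}\|\le C\tau^n\qquad(x\in\supp\mu,\ n\ge1).
\]
If $\dim F=k$ and $\lambda_k>0$, then for almost every $x$ the set
\[
W^k(x)=\Big\{y:\ \limsup_{n\to\infty}\tfrac1n\log d(f^{-n}x,f^{-n}y)\le-\lambda_k\Big\}
\]
is an immersed $C^1$ manifold tangent to $F(x)$ \cite{ABC}. A measurable partition $\xi$ is \emph{subordinate} to $W^k$ if $\xi(x)$ is a neighborhood of $x$ in $W^k(x)$ for almost every $x$, and \emph{increasing} if $f^{-1}\xi$ refines $\xi$. The partial entropy is $h^k_\mu(f)=H_\mu(\xi\mid f\xi)$ for any increasing subordinate $\xi$. Neither this number nor the absolute continuity of the conditional measures depends on $\xi$; see \cite{WWZ,GTY,DGT}. When $F$ carries all the positive exponents, absolute continuity on $W^k$ is the SRB property.

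Our condition on the modulus is
\begin{equation}\label{S}\tag{S}
\int_0^1\omega(r)^2\,\log\frac1r\;\frac{dr}r<\infty .
\end{equation}

\begin{maintheorem}\label{main}
Let $\omega$ satisfy \eqref{S}, let $f\in\Diff^{1+\omega}(M)$, and let $\mu$ be an ergodic invariant probability measure with a dominated splitting $T_{\supp\mu}M=E\oplus F$, where $\dim F=k$ and $\lambda_k>0$. The following are equivalent.
\begin{enumerate}
\item $h^k_\mu(f)=\lambda_1+\dots+\lambda_k$.
\item The conditional measures of $\mu$ on $W^k$ are absolutely continuous with respect to leaf volume.
\end{enumerate}
In that case, for a suitable subordinate partition, the relative entropy of the conditional measure with respect to normalized volume on the atom is $\mu$-integrable.
\end{maintheorem}

For Dini moduli the equivalence is the main theorem of \cite{DGT}, and (2)$\Rightarrow$(1) is known in class $C^1$ \cite{WWZ}. The Dini condition says that the sequence $2^j\omega(e^{-2^j})$ is in $\ell^1$, whereas \eqref{S} says that it is in $\ell^2$. For example, a modulus equal near $0$ to
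\[
\frac1{\log(1/r)\,(\log\log(1/r))^{p}}
\]
is Dini exactly when $p>1$, and satisfies \eqref{S} exactly when $p>1/2$.

The proofs in \cite{LY,DGT} write the density as an infinite product of Jacobian ratios. Under \eqref{S} the series that controls this product may diverge. We estimate instead the relative entropy of $\mu$ with respect to leaf volume, one scale at a time. The entropy formula bounds its increments by the difference between two averages of the logarithmic Jacobian. Pinsker's inequality bounds this difference by square roots of the same increments. Condition \eqref{S} allows the two estimates to be combined into a uniform bound.

Square-summability conditions have appeared before in symbolic dynamics, for the uniqueness of $g$-measures \cite{JO} and for eigenfunctions of transfer operators of long-range potentials such as Dyson's \cite{JOP,EFMV}. We do not use those results.

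\subsection{Optimality of the hypotheses}

Condition \eqref{S} cannot be weakened, even under uniform hyperbolicity.

\begin{theorem}\label{anosov}
Let $\omega$ be any modulus that does not satisfy \eqref{S}. There is an Anosov diffeomorphism $f\in\Diff^{1+\omega}(\T^2)$ with an ergodic measure $\mu$ such that $h^1_\mu(f)=h_\mu(f)=\lambda_1$ and the conditional measures of $\mu$ on unstable manifolds are singular. Moreover, $f$ has no SRB measure.
\end{theorem}

Domination cannot be dropped from Main Theorem~\ref{main}, nor from the theorem of \cite{DGT}. Call $\omega$ \emph{H\"older} if $\omega(r)=O(r^\alpha)$ as $r\to0$ for some $\alpha>0$.

\begin{theorem}\label{nodom}
Let $\omega$ be any modulus that is not H\"older. There are $f\in\Diff^{1+\omega}(\T^7)$ and an ergodic measure $\mu$ with $\lambda_1>0\ge\lambda_2$ such that:
\begin{enumerate}
\item for almost every $x$, the set $W^1(x)$ is an immersed $C^\infty$ curve, and it contains every point backward asymptotic to $x$;
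\item $H_\mu(\xi\mid f\xi)=h_\mu(f)=\lambda_1$ for an increasing partition $\xi$ subordinate to $W^1$;
\item the conditional measures of $\mu$ on $W^1$ are singular.
\end{enumerate}
\end{theorem}

Together with \cite{LY,Brown}, this shows that the Ledrappier--Young characterization holds for all $C^{1+\omega}$ diffeomorphisms of closed manifolds if and only if $\omega$ is H\"older. In the $C^1$ examples of \cite{Pugh,BCS} the invariant manifolds themselves break down, whereas here they are smooth. Our measure has four zero exponents. We do not know whether there is an example on a surface, or one with a hyperbolic measure.

\subsection{SRB measures and Gibbs-$u$ states}

\begin{corollary}\label{full}
In the setting of Main Theorem~\ref{main}, suppose that $\lambda_{k+1}\le0$. Then $\mu$ is an SRB measure if and only if $h_\mu(f)=\lambda_1+\dots+\lambda_k$.
\end{corollary}

By a partially hyperbolic attractor we mean an attracting set with a dominated splitting $E^{cs}\oplus E^u$ in which $E^u$ is uniformly expanded. A Gibbs-$u$ state is an invariant probability measure on it with absolutely continuous conditional measures on strong unstable leaves.

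\begin{corollary}\label{gibbs}
For a modulus $\omega$, the following are equivalent.
\begin{enumerate}
\item $\omega$ satisfies \eqref{S}.
\item Every partially hyperbolic attractor of a $C^{1+\omega}$ diffeomorphism carries an ergodic Gibbs-$u$ state.
\item Every $C^{1+\omega}$ Anosov diffeomorphism has an SRB measure.
\end{enumerate}
\end{corollary}

Section~\ref{sec:moduli} collects facts about moduli. Section~\ref{sec:geom} constructs a partition on which the oscillation of the Jacobian is uniformly controlled. Section~\ref{sec:main} proves Main Theorem~\ref{main}, and Section~\ref{sec:appl} derives the corollaries. Section~\ref{sec:examples} proves Theorems~\ref{anosov} and~\ref{nodom}.

\section{Moduli of continuity}\label{sec:moduli}

As in \cite{DGT}, a \emph{modulus} is a continuous, non-decreasing, concave function $\omega\colon[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. A map is $C^{1+\omega}$ if, in a finite atlas, its derivative satisfies $\|Df(x)-Df(y)\|\le C\omega(d(x,y))$. By concavity, $\omega(r)/r$ is non-increasing. Hence $\omega(tr)\le t\omega(r)$ for $t\ge1$, and the class $C^{1+\omega}$ contains $C^{1,1}$ and is closed under composition.

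\begin{lemma}\label{sum}
Let $\chi>0$ and let $K\ge2$ be an integer. Condition \eqref{S} is equivalent to each of
\[
\sum_n n\,\omega(e^{-\chi n})^2<\infty,\qquad
\sum_j\big(K^j\omega(e^{-\chi K^j})\big)^2<\infty .
\]
The Dini condition is equivalent to $\sum_jK^j\omega(e^{-\chi K^j})<\infty$, and so implies \eqref{S}.
\end{lemma}

\begin{proof}
Substitute $r=e^{-\chi t}$. Split the integrals at the integers or at the powers of $K$, and use the monotonicity of $\omega$.
\end{proof}

\begin{lemma}\label{nonholder}
If $\omega$ is not H\"older and $a,\epsilon>0$, then $\omega(e^{-an})\ge e^{-\epsilon n}$ for infinitely many positive integers $n$.
\end{lemma}

\begin{proof}
Otherwise monotonicity gives $\omega(r)\le e^{\epsilon}r^{\epsilon/a}$ for all small $r$.
\end{proof}

\section{Geometric structures}\label{sec:geom}

In this section and the next, $f$ and $\mu$ are as in Main Theorem~\ref{main}.

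\subsection{Unstable manifolds and subordinate partitions}

We use two facts from the $C^1$ theory.

\begin{itemize}
\item[(W1)] There is $\chi>0$ such that the following holds for almost every $x$. The set $W^k(x)$ is an injectively immersed $C^1$ manifold with $T_xW^k(x)=F(x)$ and $fW^k(x)=W^k(fx)$. If $V\subset W^k(x)$ is compact in the leaf, then $\diam f^{-n}V=O(e^{-\chi n})$. For large $n$, the set $f^{-n}V$ lies in the plaque at $f^{-n}x$ of a continuous family of $C^1$ discs, indexed by $\supp\mu$ and tangent to $F$ at their centers.
\item[(W2)] There is an increasing measurable partition $\zeta$ subordinate to $W^k$ whose atoms are relatively compact Borel subsets of the leaves.
\end{itemize}

For (W1), see \cite[Theorem~5.5]{HPS} and \cite[Section~8]{ABC}; the construction is also carried out in \cite[Section~3]{DGT}. The partition in (W2) is that of Ledrappier--Strelcyn \cite{LS}; see \cite{WWZ,GTY} and \cite[Section~4]{DGT} for the present setting.

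For $y$ in an unstable leaf $W$, put
\[
\varphi(y)=\log|\det(Df|_{T_yW})|.
\]
This function is bounded, and $\int\varphi\,d\mu=\lambda_1+\dots+\lambda_k$. We write $\osc(\varphi,V)=\sup_V\varphi-\inf_V\varphi$.

\subsection{Oscillation of the Jacobian}

The next lemma is a form of the graph-transform estimate of \cite[Section~3]{DGT}. It needs no summability assumption on $\omega$.

\begin{lemma}\label{osc}
For almost every $x$ and every compact $V\subset W^k(x)$, we have $\osc(\varphi,f^{-n}V)=O(\omega(e^{-\chi n}))$ as $n\to\infty$.
\end{lemma}

\begin{proof}
The action of $Df^N$ on $k$-planes has derivative $L\mapsto Df^N|_E\circ L\circ(Df^N|_F)^{-1}$ at $F$, where $L\in\mathrm{Hom}(F,E)$. By domination and compactness, there are $N$ and a neighborhood $\mathcal U$ of $\{F(z):z\in\supp\mu\}$ in the Grassmann bundle such that $Df^N$ at least halves the distance between any two planes of $\mathcal U$ with the same base point.

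Let $y,z\in V$, $y_n=f^{-n}y$ and $z_n=f^{-n}z$. Transport the tangent plane of the leaf at $y_n$ to $z_n$ along the short geodesic. Let $\delta_n$ be its distance from the tangent plane of the leaf at $z_n$. By (W1), both planes lie in $\mathcal U$ for $n\ge n_0(V)$. Since $f^N$ is $C^{1+\omega}$,
\[
\delta_n\le\tfrac12\delta_{n+N}+C\omega\big(d(y_{n+N},z_{n+N})\big)
\le\tfrac12\delta_{n+N}+C_V\,\omega(e^{-\chi n}).
\]
The $\delta_n$ are bounded, so iteration gives $\delta_n\le2C_V\omega(e^{-\chi n})$. Finally,
$|\varphi(y_n)-\varphi(z_n)|\le C\big(\delta_n+\omega(d(y_n,z_n))\big)$.
\end{proof}

The implied constant depends on $V$, and we have no integrability for it. A stopping time removes this dependence.

\begin{proposition}\label{partition}
There are $C_*>0$ and an increasing measurable partition $\xi$ subordinate to $W^k$, with relatively compact atoms, such that $\xi_n=f^{-n}\xi$ satisfies
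\[
\diam\xi_n(x)\le C_*e^{-\chi n},\qquad
\osc(\varphi,\xi_n(x))\le v_n:=C_*\,\omega(e^{-\chi n})
\]
for almost every $x$ and all $n\ge0$.
\end{proposition}

\begin{proof}
Let $\Omega$ be the union of the atoms $V$ of $\zeta$ such that $\diam f^{-n}V\le C_*e^{-\chi n}$ and $\osc(\varphi,f^{-n}V)\le C_*\omega(e^{-\chi n})$ for all $n\ge0$. By (W1), (W2) and Lemma~\ref{osc}, we can choose $C_*$ so that $\mu(\Omega)>0$. Set
\[
t(x)=\min\{t\ge0:f^tx\in\Omega\},\qquad \xi(x)=(f^{-t(x)}\zeta)(x).
\]
By ergodicity, $t$ is finite almost everywhere. It is constant on $\xi(x)$, because $\zeta$ is increasing and $\Omega$ is a union of atoms. Thus $\xi$ is a measurable partition subordinate to $W^k$. It is increasing because $t(x)\le t(fx)+1$. Each atom of $\xi_n$ has the form $f^{-(n+t)}V$ with $t\ge0$ and $V\subset\Omega$ an atom of $\zeta$. This gives both bounds.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

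Let $\mu^n_x$ be the conditional measure of $\mu$ on $\xi_n(x)$, and let $m^n_x$ be the normalized leaf volume on $\xi_n(x)$. By invariance,
\[
h:=h^k_\mu(f)=\int-\log\mu^{n-1}_x(\xi_n(x))\,d\mu(x)\qquad(n\ge1).
\]
We write $\KL(\nu\mid m)=\int\log(d\nu/dm)\,d\nu$ for relative entropy, with value $+\infty$ if $\nu\not\ll m$. We use the following standard lemma.

\begin{lemma}[{\cite[Proposition~2.2]{LS}}]\label{cob}
In a probability-preserving system $(f,\mu)$, let $R$ be positive, finite and measurable. If $\log(R\circ f/R)$ is bounded above or bounded below, then it is integrable with integral zero.
\end{lemma}

Until the end of Proposition~\ref{bounded}, assume the entropy formula $h=\int\varphi\,d\mu$. For $0\le n\le p$ define
\[
H(n,p)=\int\log\frac{\mu^n_x(\xi_p(x))}{m^n_x(\xi_p(x))}\,d\mu(x),\qquad
I_n=\int\Big(\int\varphi\,dm^n_x\Big)d\mu(x).
\]
The measure $\mu^n_x$ is carried by the countably many atoms of $\xi_p$ in $\xi_n(x)$ that have positive volume. These atoms, together with the rest of $\xi_n(x)$ as one more cell, form a countable partition $\mathcal Q_x$. The number $H(n,p)$ is the $\mu$-average of the relative entropy of $\mu^n_x$ with respect to $m^n_x$ on $\mathcal Q_x$. Hence $H(n,p)\ge0$. Since conditional probabilities multiply,
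\begin{equation}\label{add}
H(n,p)=\sum_{i=n+1}^pH(i-1,i).
\end{equation}

\begin{lemma}\label{increment}
For $n\ge1$, we have $H(n-1,n)\le I_n-\int\varphi\,d\mu+v_n^2/8$.
\end{lemma}

\begin{proof}
Let $R(x)=\vol\xi_{n-1}(x)$. Since $f$ maps $\xi_n(x)$ onto $\xi_{n-1}(fx)$, we have $R(fx)=\vol(\xi_n(x))\int e^\varphi\,dm^n_x$. Therefore
\[
0\le-\log m^{n-1}_x(\xi_n(x))=\log\int e^\varphi\,dm^n_x-\log\frac{R(fx)}{R(x)}.
\]
As $\varphi$ is bounded, Lemma~\ref{cob} gives
\[
H(n-1,n)=\int\log\Big(\int e^\varphi\,dm^n_x\Big)d\mu(x)-h.
\]
By Hoeffding's lemma and Proposition~\ref{partition}, $\log\int e^\varphi\,dm^n_x\le\int\varphi\,dm^n_x+v_n^2/8$. Now use $h=\int\varphi\,d\mu$.
\end{proof}

\begin{lemma}\label{pinsker}
For $0\le n\le p$,
\[
|I_n-I_p|\le v_n\sqrt{H(n,p)/2},\qquad \Big|I_p-\int\varphi\,d\mu\Big|\le v_p.
\]
\end{lemma}

\begin{proof}
The second bound is immediate from Proposition~\ref{partition}. For the first, let $\bar\varphi$ be the conditional expectation of $\varphi$ on $\mathcal Q_x$ with respect to $m^n_x$. Then $\int\bar\varphi\,dm^n_x=\int\varphi\,dm^n_x$, and $\bar\varphi(y)=\int\varphi\,dm^p_y$ for $\mu^n_x$-almost every $y$. Thus
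\[
I_n-I_p=\int\Big(\int\bar\varphi\,d(m^n_x-\mu^n_x)\Big)d\mu(x).
\]
The function $\bar\varphi$ is constant on the cells of $\mathcal Q_x$ and has oscillation at most $v_n$. By Pinsker's inequality, the inner integral is at most
$v_n\big(\frac12\KL(\mu^n_x|_{\mathcal Q_x}\mid m^n_x|_{\mathcal Q_x})\big)^{1/2}$
in absolute value. Integrate and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}\label{bounded}
$\sup_nH(0,n)<\infty$.
\end{proposition}

\begin{proof}
Put $D_i=H(2^i,2^{i+1})$ and $c_i=2^iv_{2^i}$. By Lemma~\ref{sum}, $\sum c_i^2$ and $\sum v_n^2$ are finite. Fix $J$, and let $2^j<n\le2^{j+1}$ with $0\le j\le J$. Apply Lemma~\ref{pinsker} along the chain $n,2^{j+1},2^{j+2},\dots,2^{J+1}$. Since $H(n,2^{j+1})\le D_j$, we get
\[
\Big|I_n-\int\varphi\,d\mu\Big|\le\sum_{i=j}^Jv_{2^i}\sqrt{D_i/2}+v_{2^{J+1}}.
\]
Insert this in Lemma~\ref{increment} and sum over $2\le n\le2^{J+1}$. The term of index $i$ occurs for fewer than $2^{i+1}$ values of $n$. By \eqref{add},
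\[
\sum_{i=0}^JD_i\le\sum_{i=0}^Jc_i\sqrt{2D_i}+c_{J+1}+\frac18\sum_nv_n^2 .
\]
Each $D_i$ is finite by Lemma~\ref{increment}, and $c_i\sqrt{2D_i}\le c_i^2+D_i/2$. Hence
\[
H(1,2^{J+1})=\sum_{i=0}^JD_i\le2\sum_ic_i^2+2\sup_ic_i+\frac14\sum_nv_n^2 .
\]
The right side does not depend on $J$, and $H(0,1)$ is finite.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main}]
Assume (1). Let $\nu^n_x=\int m^n_y\,d\mu^0_x(y)$. This measure spreads the $\mu^0_x$-mass of each atom of $\xi_n$ uniformly over that atom, so
\[
\int\KL(\nu^n_x\mid m^0_x)\,d\mu(x)=H(0,n).
\]
The diameters of the atoms tend to zero, so $\nu^n_x\to\mu^0_x$ weakly as measures on $M$. Relative entropy is weakly lower semicontinuous. Fatou's lemma and Proposition~\ref{bounded} give
\[
\int\KL(\mu^0_x\mid m^0_x)\,d\mu(x)\le\sup_nH(0,n)<\infty.
\]
This proves (2) and the last assertion.

For completeness we recall the argument of \cite{LS} for the converse. Let $\varrho$ be the density of the measures $\mu^0_x$ with respect to leaf volume. The identity $f_*\mu^1_x=\mu^0_{fx}$ gives
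\[
0\le-\log\mu^0_x(\xi_1(x))=\varphi(x)+\log\frac{\varrho(fx)}{\varrho(x)}
\]
almost everywhere. Lemma~\ref{cob} yields $h=\int\varphi\,d\mu$. This argument works for any increasing subordinate partition and uses neither \eqref{S} nor ergodicity.
\end{proof}

\section{Applications: SRB measures and Gibbs-$u$ states}\label{sec:appl}

\begin{proof}[Proof of Corollary~\ref{full}]
Tong \cite[Theorem~1.2]{Tong} proved that, for an ergodic measure of a $C^1$ diffeomorphism, metric entropy equals unstable entropy whenever the splitting into positive and non-positive Oseledets bundles is dominated on the support. Thus $h_\mu(f)=h^k_\mu(f)$, and Main Theorem~\ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gibbs}]
Assume (1). By \cite[Corollary~1.5]{CYZ}, a partially hyperbolic attractor of a $C^1$ diffeomorphism carries an invariant probability measure whose entropy along the strong unstable leaves equals the integral of $\log|\det Df|_{E^u}|$. Both quantities are averages over the ergodic components. On each component the first is at most the second, by the partial Ruelle inequality \cite{WWZ,CYZ}. Hence equality holds on almost every component. Main Theorem~\ref{main} with $F=E^u$ gives (2). Statement (3) is a special case of (2), and (3) implies (1) by Theorem~\ref{anosov}.
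\end{proof}

\section{Counterexamples}\label{sec:examples}

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $\T^2$. Its eigenvalues are $\lambda^{\pm1}$, with $\lambda=(3+\sqrt5)/2>2$. Let $\e_\pm$ be corresponding orthonormal eigenvectors, and let $\partial_\pm$ be the derivatives along them. The letters $C,c$ denote positive absolute constants that may change from line to line.

Both examples use infinitely many conjugacies, in the spirit of Anosov and Katok \cite{AK}. Each conjugacy slides points along the lines $u+\R\e_+$.

\subsection{Singular compositions}

The following lemma is a variant of Zygmund's singularity criterion for Riesz products \cite[Chapter~V, \S7]{Zyg}.

\begin{lemma}\label{riesz}
Let $n_1<n_2<\cdots$ be positive integers and $\ell_j=2^{-n_j}$. Let $\psi_j\in C^2(\R)$ satisfy
\begin{equation}\label{scales}
|\psi_j|\le4^{-j}\ell_j,\qquad|\psi_j'|\le\tfrac12,\qquad|\psi_j''|\le4^{-j}/\ell_{j+1},
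\end{equation}
and put $g_j=\mathrm{id}+\psi_j$. Then $G_j=g_1\circ\dots\circ g_j$ converges uniformly to a homeomorphism $G$ of $\R$. Suppose also that the mean of $(\psi_j')^2$ on every interval of length $\ell_j$ is at least $s_j\ge0$, with $\sum s_j=\infty$. Then $G_*\Leb$ is singular.
\end{lemma}

\begin{proof}
Convergence follows from $|G_j-G_{j-1}|\le2^{j}4^{-j}\ell_j$. Any finite or infinite composition $g_{i+1}\circ g_{i+2}\circ\cdots$ moves points by at most $\ell_{i+1}/3$, and $\Lip(\log g_i')\le2\cdot4^{-i}/\ell_{i+1}$. Put $\Pi_j=\prod_{i\le j}g_i'$. By the chain rule,
\[
|\log G_j'(t')-\log\Pi_j(t)|\le\sum_{i\le j}2\cdot4^{-i}\big(2+\tfrac13\big)\le2
\quad\text{if }|t'-t|\le2\ell_{j+1}.
\]
Writing $G=G_j\circ(g_{j+1}\circ\cdots)$, we deduce that
\begin{equation}\label{quot}
\tfrac13e^{-2}\,\Pi_j(t)\le\frac{G(t+\ell_{j+1})-G(t)}{\ell_{j+1}}\le2e^2\,\Pi_j(t).
\end{equation}
So the non-decreasing map $G$ is strictly increasing. It is onto because $G-\mathrm{id}$ is bounded.

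For $|z|\le\frac12$ we have $\sqrt{1+z}\le1+z/2-z^2/16$. On an interval of length $\ell_j$, the mean of $\sqrt{g_j'}$ is therefore at most $1+4^{-j}-s_j/16$. On the same interval, the oscillation of $\log\sqrt{\Pi_{j-1}}$ is at most $\sum_{i<j}4^{-i}\ell_j/\ell_{i+1}\le2^{1-j}$. Subdividing a unit interval $I$ into such intervals gives
\[
\int_I\sqrt{\Pi_j}\le\exp\big(2^{1-j}+4^{-j}-s_j/16\big)\int_I\sqrt{\Pi_{j-1}}.
\]
If $\sum s_j=\infty$, Fatou's lemma gives $\liminf\Pi_j=0$ almost everywhere. By \eqref{quot}, $G'=0$ on a set of full measure. The image of this set is null and carries $G_*\Leb$.
\end{proof}

\subsection{Anosov diffeomorphisms without SRB measures}

We need functions of size one that oscillate at an exponentially small scale and are almost invariant under $A$.

\begin{lemma}\label{slow}
There are $C_0,c_0>0$ such that, for every large integer $n$, there is $\Psi\in C^\infty(\T^2)$ with the following properties, where $w=\partial_+\Psi$:
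\begin{enumerate}
\item $|w|\le1$ and $|w\circ A-w|\le3/n$;
\item $|\Psi|\le4^{-n}$, $|\partial_-\Psi|\le4^{-n}$ and $\|\Psi\|_{C^2}\le2^{C_0n}$;
\item the mean of $w^2$ on each segment of length $2^{-n}$ parallel to $\e_+$ is at least $c_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B_r=\{s\e_++s'\e_-:|s|,|s'|\le r\}$, and take $r^2=1/(64n)$. Let $i\ge0$. In $\R^2$, the set $A^iB_r$ meets a translate $B_r+z$ in area at most $4r^2\lambda^{-i}$. It does so only if $z$ lies in a rectangle with sides $4r\lambda^i$ and $4r$. The image of this rectangle under $A^{-\lfloor i/2\rfloor}$ has diameter at most $Cr\lambda^{i/2}$, so it contains at most $C(1+r^2\lambda^i)$ points of $\Z^2$. On the torus, therefore,
\[
\Leb(B_r\cap A^iB_r)\le C(r^2\lambda^{-i}+r^4).
\]
It follows that $X=\sum_{|i|\le n/2}1_{B_r}\circ A^i$ satisfies $\int X\ge c$ and $\int X^2\le C$. By Cauchy--Schwarz, $\Leb\{X>0\}\ge c$.

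Choose $\beta$ with $1_{B_r}\le\beta\le1_{B_{2r}}$ and $\Lip\beta\le2/r$. Set
\[
w_0=\max_{i\in\Z}\,(1-|i|/n)_+\;\beta\circ A^i .
\]
Then $0\le w_0\le1$, $|w_0\circ A-w_0|\le1/n$ and $\Lip w_0\le2\lambda^n/r$. Moreover, $w_0\ge\frac12$ on $\{X>0\}$, and $w_0=0$ outside a set of measure $2n\cdot16r^2=\frac12$. So the variance of $w_0$ is at least $c$.

Mollify $w_0$ at scale $r\lambda^{-n}/(2n)$, which changes it by at most $1/n$, and subtract the mean. For large $n$ the resulting function $w_1$ satisfies
\[
|w_1|\le1,\quad|w_1\circ A-w_1|\le3/n,\quad\int w_1=0,\quad\int w_1^2\ge c,\quad\|w_1\|_{C^6}\le2^{Cn}.
\]
The slope of $\e_+$ is a quadratic irrational, so $|\langle z,\e_+\rangle|\ge c/|z|$ for $z\in\Z^2\setminus\{0\}$. Fourier series give smooth functions $\Xi_1,\Xi_2$, with $C^2$ norms at most $2^{Cn}$, such that
\[
\partial_+\Xi_1=w_1,\qquad\partial_+\Xi_2=w_1^2-\int w_1^2.
\]
Put $\Psi=\lambda^{-m}\Xi_1\circ A^m$, where $m=C_1n$ and $C_1$ is a large fixed integer. Then $w=w_1\circ A^m$ and $\partial_-\Psi=\lambda^{-2m}(\partial_-\Xi_1)\circ A^m$. This gives (1) and (2). The mean in (3) differs from $\int w_1^2$ by at most $2^{n+1}\lambda^{-m}\sup|\Xi_2|$, which tends to zero.
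\end{proof}

\begin{proof}[Proof of Theorem~\ref{anosov}]
\emph{Step 1: amplitudes.}
Let $K$ be a large integer; the constants $C$ below do not depend on it. Put
\[
n_j=K^j,\qquad\ell_j=2^{-n_j},\qquad\omega_j=\min\{1/n_j,\ \omega(\ell_{j+1})\}\qquad(j\ge1).
\]
The sequence $\omega_j$ decreases to zero, and $(n_j\omega_j)\notin\ell^2$ by Lemma~\ref{sum}. Let $a_j'=n_j(\omega_j-\omega_{j+1})/2\in[0,\frac12]$. Since $n_j\omega_j=2\sum_{i\ge0}K^{-i}a'_{j+i}$, we have $(a_j')\notin\ell^2$. Let $a_j=a_j'$ if $a_j'\ge2^{-j}$, and $a_j=0$ otherwise. With $b_j=a_j/n_j$,
\begin{equation}\label{ampl}
\sum_ja_j^2=\infty,\qquad\sum_{i\ge j}b_i\le\omega_j,\qquad b_j=0\ \text{ or }\ b_j\ge4^{-n_j}.
\end{equation}

\emph{Step 2: conjugacies.}
Let $\Psi_j,w_j$ be given by Lemma~\ref{slow} with $n=n_j$. Define smooth diffeomorphisms
\[
g_j(u)=u+a_j\Psi_j(u)\e_+,\qquad G_j=g_1\circ\dots\circ g_j,\qquad f_j=G_j\circ A\circ G_j^{-1},
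\]
with $G_0=\mathrm{id}$. For large $K$, Lemma~\ref{riesz} applies on every line $u+\R\e_+$, with $s_j=c_0a_j^2$. Thus $G_j$ converges uniformly to a continuous map $G$ that is a bijection of each line. So $G$ is a homeomorphism of $\T^2$, and it sends length on each line to a singular measure.

In the basis $(\e_+,\e_-)$, we have $DG_j=\left(\begin{smallmatrix}p_j&q_j\\0&1\end{smallmatrix}\right)$, where
\begin{equation}\label{pq}
p_j=(p_{j-1}\circ g_j)(1+a_jw_j),\qquad
q_j=q_{j-1}\circ g_j+(p_{j-1}\circ g_j)\,a_j\partial_-\Psi_j.
\end{equation}
With $R_j=(p_j\circ A)/p_j$,
\begin{equation}\label{Df}
Df_j\circ G_j=\begin{pmatrix}\lambda R_j&\lambda^{-1}q_j\circ A-\lambda R_jq_j\\0&\lambda^{-1}\end{pmatrix}.
\end{equation}
We have $2^{-j}\le p_j\le2^j$ and $\|Dg_j^{\pm1}\|\le C$. By the chain rule and Lemma~\ref{slow}(2), the Lipschitz constants of $\log p_j$, $q_j$, $Df_j$ and $Df_j\circ G_j$ are at most
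\begin{equation}\label{lip}
C^j2^{C_0n_j}\le2^{-4n_j}/\ell_{j+1},
\end{equation}
provided $K$ is large.

\emph{Step 3: convergence.}
The map $g_j$ moves points by at most $a_j4^{-n_j}$. By \eqref{lip}, composing any of the four functions of index $j-1$ with $g_j$ changes it by at most $a_j2^{-n_j}\le b_j$. Now \eqref{pq} and Lemma~\ref{slow} give
\[
|q_j-q_{j-1}|\le2b_j,\qquad
|\log R_j-\log R_{j-1}|\le2b_j+2a_j|w_j\circ A-w_j|\le8b_j.
\]
Since $\sum b_j\le1/K$, the functions $q_j$ and $\log R_j$ are uniformly bounded and converge uniformly. By \eqref{Df}, $\|Df_j\circ G_j-Df_{j-1}\circ G_{j-1}\|\le Cb_j$. Also $\|Df_{j-1}\circ G_j-Df_{j-1}\circ G_{j-1}\|\le b_j$. Hence
\[
\Delta_j:=Df_j-Df_{j-1}\quad\text{satisfies}\quad\|\Delta_j\|\le Cb_j.
\]
The fixed points $G_j(0)$ of $f_j$ converge. So $f_j$ converges in $C^1$ to a map $f$ with $f\circ G=G\circ A$, at $C^1$ distance at most $C/K$ from $A$. For large $K$, it is an Anosov diffeomorphism. It preserves and expands the foliation parallel to $\e_+$, which is therefore its unstable foliation.

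\emph{Step 4: regularity.}
If $b_j=0$, then $\Delta_j=0$. Otherwise \eqref{ampl} and \eqref{lip} give
\[
\Lip\Delta_j\le2^{1-4n_j}/\ell_{j+1}\le2^{-j}b_j/\ell_{j+1}\le2^{-j}\omega(\ell_{j+1})/\ell_{j+1}.
\]
Let $d(x,y)=r>0$. Since $\omega(t)/t$ is non-increasing, \eqref{ampl} gives
\[
\|Df(x)-Df(y)\|\le\sum_{\ell_{j+1}>r}2^{-j}\omega(r)+C\sum_{\ell_{j+1}\le r}b_j\le C\omega(r).
\]

\emph{Step 5: the measure.}
The logarithm of the unstable derivative of $f$, composed with $G$, is the uniform limit of $\log\lambda+\log p_j\circ A-\log p_j$. So its integral is $\log\lambda$ for every invariant probability measure. Let $\mu=G_*\Leb$. The map $G$ carries increasing subordinate partitions for $A$ to such partitions for $f$. Hence $h^1_\mu(f)=h_\mu(f)=\log\lambda=\lambda_1$. The conditional measures of $\mu$ are singular by Step~2.

An SRB measure would have entropy at least $\log\lambda$, by the argument at the end of Section~\ref{sec:main}. It would then equal $\mu$, the unique measure of maximal entropy. So there is none.
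\end{proof}

\subsection{An example without domination}

We now prove Theorem~\ref{nodom}. The map is a skew product over a zero-entropy diffeomorphism with rare but very long slow passages. During a passage, an auxiliary coordinate $y$ first expands faster than $\e_+$, and then more slowly. This amplifies an exponentially small perturbation of the derivative into a distortion of size one along $\e_+$. A much later passage removes the distortion. At a typical point, infinitely many of these distortions are present at once. The use of a lack of domination to amplify perturbations is familiar from \cite{Pugh,Bochi,BCS}.

\begin{proof}[Proof of Theorem~\ref{nodom}]
\emph{Step 1: the base.}
Write $|\sigma|$ for the distance from $\sigma\in\T^3$ to $0$. Fix a badly approximable vector $\alpha$, such as $(2^{1/4},2^{1/2},2^{3/4})$ \cite[Chapter~II]{Schmidt}. Thus $|i\alpha|\ge c_1i^{-1/3}$ for all $i\ge1$, with $0<c_1\le1$. By Lemma~\ref{nonholder}, we can choose integers $n_j$ such that, with $\delta_j=n_j^{-1/3}$,
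\begin{equation}\label{nj}
n_j\ge8^j,\quad n_{j+1}\ge jn_j,\quad\delta_{j+1}\le\frac{c_1\delta_j}{100},\quad
\omega(e^{-jn_j})\ge\exp(-4^{-j}n_j).
\end{equation}
Let $Q(\sigma)=\frac13\sum_{i=1}^3\sin^2\pi\sigma_i$, which is comparable to $|\sigma|^2$. Set
\[
L=\frac1Q+\sum_{j\ge1}\frac{2^{-j}\delta_j}{(Q+\delta_j^2)^2},\qquad\rho=\frac1L,\qquad\rho(0)=0.
\]
Then $\int_{\T^3}L\le C$. Each summand, and hence $L$, satisfies $|DL|\le CL/\sqrt Q$ and $|D^2L|\le CL/Q$. Since $\rho\le Q\le1$, the function $\rho$ is $C^{1,1}$ on $\T^3$. It is smooth away from $0$.

Let $\Theta\cong\T^4$ be the quotient of $\T^3\times\R$ by $(\sigma,s+10)\sim(\sigma+\alpha,s)$, with fundamental domain $-5\le s<5$. Choose a smooth $\chi_0$ with $1_{[-3,3]}\le\chi_0\le1_{[-4,4]}$. Let $\phi^t$ be the flow of
\[
v\,\partial_s,\qquad v=\chi_0(s)\rho(\sigma)+1-\chi_0(s).
\]
It preserves the probability measure $P$ proportional to $v^{-1}d\sigma\,ds$. It is ergodic, being a special flow over the rotation by $\alpha$. So all but countably many of its time-$t$ maps are ergodic. After multiplying $v$ and $\rho$ by one constant in $[\frac12,1]$, we may assume that $T=\phi^1$ is ergodic.

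The map $T$ is a $C^{1,1}$ diffeomorphism. Its derivative is triangular with diagonal $(1,1,1,v\circ T/v)$. By Lemma~\ref{cob}, all its exponents vanish, and $h_P(T)=0$ by Ruelle's inequality.

\emph{Step 2: tubes.}
By Dirichlet's theorem, there is $1\le N_j\le n_j$ with $|N_j\alpha|\le2\delta_j$. Necessarily $N_j\ge cn_j$. Let $U_j$ be an open ball of radius $c_1\delta_j/8$ whose center is at distance $c_1\delta_j/4$ from $0$. The balls $U_j+i\alpha$, $0\le i\le N_j$, are at mutual distance at least $c_1\delta_j/2$, and at distance at least $c_1\delta_j/8$ from $0$. The first and last lie in $\{|\sigma|\le3\delta_j\}$.

Let $\mathcal T_j\subset\Theta$ be the embedded tube $U_j\times(-5,10N_j+5)$. It consists of $N_j+1$ successive blocks, one over each ball. Let $S_j$ be the part of the first and last blocks where $|s|\le3$ in the fundamental domain. By \eqref{nj} and the definition of $L$,
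\begin{equation}\label{nest}
S_j\cap\mathcal T_i=\emptyset\quad(i<j),\qquad \rho\le C2^j/n_j\quad\text{on }S_j.
\end{equation}
In particular, the $S_j$ are disjoint.

For $\sigma\in U_j$ and $0\le i\le N_j$, the value $L(\sigma+i\alpha)$ is at most $C$ times the mean of $L$ on the ball of radius $c_1\delta_j/16$ around that point. These balls are disjoint. Hence $\sum_{i=0}^{N_j}L(\sigma+i\alpha)\le Cn_j$. So $v\ge\rho\ge c/n_j$ on $\mathcal T_j$, and the flow time $t_j(\theta)$ since entering the tube satisfies $0<t_j\le Cn_j$.

From now on we use only indices $j\ge j_0$, where $j_0$ is large, and put $S=\bigcup_{j\ge j_0}S_j$. In particular, $\rho\le1/10$ on $S$. Choose a smooth function $\kappa\colon\Theta\to(0,e^4]$ that equals $e^{-s}$ for $|s|\le3$ and is so small on $\{|s|\ge4\}$ that
\begin{equation}\label{Lambda}
\int\log\Lambda\,dP<0,\qquad\text{where }\Lambda=\lambda(\kappa+2\cdot1_S).
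\end{equation}

\emph{Step 3: amplitudes.}
Choose a smooth $\chi_1$ with $1_{[-1,1]}\le\chi_1\le1_{[-2,2]}$. For $\sigma$ in the first or last ball and $s\in\R$, set
\[
b_0(\sigma,s)=\chi_1(s)\exp\Big(-\frac{s(s-\rho)}{2\rho}\Big),\qquad
Z=\sum_{i\in\Z}b_0(\sigma,s+i\rho),\qquad b=\frac{b_0}Z,
\]
where $\rho=\rho(\sigma)$. We have $Z\ge1$, because some $s+i\rho$ lies in $[0,\rho)$. Near the support of $b$, the map $T$ is $s\mapsto s+\rho$. So $b$ sums to $1$ along each passage of a $T$-orbit through the block. Also
\[
b\circ T-\kappa b=Z^{-1}\big(\chi_1(s+\rho)-\chi_1(s)\big)\exp\Big(-\frac{s(s+\rho)}{2\rho}\Big).
\]
This vanishes unless $s+\rho>1$ or $s<-1$, so its absolute value is at most $e^{-1/(4\rho)}$.

Let $\zeta_j\colon\mathcal T_j\to[0,1]$ be the product of two smooth cutoffs. The first is a function of the entrance point. It is a rescaled fixed bump, compactly supported in $U_j$ and equal to $1$ on the concentric ball of half the radius. The second is a fixed $1$-periodic function of $t_j$, equal to $0$ near $\Z$ and to $1$ on $[\frac14,\frac34]$. Thus $\zeta_j$ is constant along each passage of a $T$-orbit through the tube.

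Define $d_j=\frac12\zeta_jb$ on the first block, $d_j=-\frac12\zeta_jb$ on the last block, and $d_j=0$ elsewhere. Put
\[
a_j(\theta)=\sum_{1\le i<t_j(\theta)}d_j(T^{-i}\theta)\quad(\theta\in\mathcal T_j),\qquad
\eta_j=d_j-(\kappa d_j)\circ T^{-1},
\]
with $a_j=0$ outside $\mathcal T_j$. Along a passage, $a_j$ rises from $0$ to $\zeta_j/2$ in the first block and returns to $0$ in the last. The functions $a_j,d_j,\eta_j$ are smooth and compactly supported in $\mathcal T_j$. The functions $d_j$, $d_j\circ T$, $\eta_j$ and $\eta_j\circ T$ vanish outside $S_j$. By \eqref{nest},
\begin{equation}\label{ad}
0\le a_j\le\tfrac12,\qquad a_j\circ T-a_j=d_j,\qquad|\eta_j|\le\exp(-c2^{-j}n_j).
\end{equation}

On the tube, the quantities $1/\rho$, $1/v$, $1/\delta_j$ and $N_j$ are $O(n_j)$. The formulas above, with $t_j=\int ds/v$, therefore bound the $C^2$ norms of $a_j,d_j,\eta_j$ by $n_j^C$. In flow-box coordinates, $P$ is a constant multiple of $d\sigma\,dt$. Considering the middle blocks, we get
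\begin{equation}\label{active}
P\{a_j=\tfrac12\}\ge c\,\delta_j^3(N_j-1)\ge c.
\end{equation}

\emph{Step 4: the diffeomorphism.}
Fix an integer $K_0$ such that $m_j=K_0n_j-\lfloor t_j\rfloor\ge2n_j$ on $\mathcal T_j$ for all $j$. Let $\psi(u)=(2\pi)^{-1}\sin2\pi u^{(1)}$, where $u^{(1)}$ is the first coordinate of $u\in\T^2$. Define
\[
\psi_j(\theta,u)=\lambda^{-m_j(\theta)}\psi(A^{m_j(\theta)}u),\qquad
g_{j,\theta}(u)=u+a_j(\theta)\psi_j(\theta,u)\e_+,
\]
with $\psi_j=0$ outside the tube. For $j<j_0$, let $g_{j,\theta}=\mathrm{id}$. The integer $m_j$ is locally constant near the supports of $a_j,d_j,\eta_j$. Along a passage, $\psi_j(T\theta,Au)=\lambda\psi_j(\theta,u)$. Hence, for all $\theta$,
\begin{equation}\label{comm}
g_{j,T\theta}(Au)=Ag_{j,\theta}(u)+\lambda d_j(\theta)\psi_j(\theta,u)\e_+.
\end{equation}
Set
\[
\varepsilon_j(\theta,x)=\eta_j(\theta)\psi_j(\theta,g_{j,\theta}^{-1}x),\qquad\varepsilon=\sum_{j\ge j_0}\varepsilon_j.
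\]
We have $|\psi_j|\le\lambda^{-2n_j}$, $|D_u\psi_j|\le1$ and $|D^2_u\psi_j|\le e^{Cn_j}$. So the diffeomorphism $(\theta,u)\mapsto(\theta,g_{j,\theta}u)$ and its inverse have first derivatives bounded by $C$ and second derivatives bounded by $e^{Cn_j}$. With \eqref{ad}, this gives
\[
\|\varepsilon_j\|_{C^1}\le C\big(\sup|\eta_j|+n_j^C\lambda^{-2n_j}\big)\le C\exp(-c2^{-j}n_j),\qquad
\|\varepsilon_j\|_{C^2}\le e^{Cn_j}.
\]
Use the first bound at distances at least $e^{-jn_j}$, and the second at smaller distances. By \eqref{nj},
\[
\sup_{z\ne z'}\frac{|D\varepsilon_j(z)-D\varepsilon_j(z')|}{\omega(d(z,z'))}
\le C\exp\big((4^{-j}-c2^{-j})n_j\big)+\exp\big((C+1-j)n_j\big).
\]
This is summable in $j$, so $\varepsilon$ is $C^{1+\omega}$. For large $j_0$ we also have $|D\varepsilon|\le1$.

Let $\iota\colon\T\to\R$ be smooth with $\iota(y)=y$ for $|y|\le\frac14$, and let $\Phi^t$ be the flow of $\iota(y)\partial_y$. On $\Theta\times\T^2\times\T\cong\T^7$, define
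\[
f(\theta,x,y)=\big(T\theta,\ x^+,\ \Phi^{\log(\lambda\kappa(\theta))}(y)+\varepsilon(T\theta,x^+)\big),\qquad
x^+=Ax+\lambda\iota(y)\e_+.
\]
This is a $C^{1,1}$ diffeomorphism followed by the shear $y\mapsto y+\varepsilon(\theta,x)$. Hence $f\in\Diff^{1+\omega}(\T^7)$. For $|y|\le y_0:=1/(4\lambda e^4)$, the last two coordinates of the image are
\begin{equation}\label{local}
x^+=Ax+\lambda y\,\e_+,\qquad y^+=\lambda\kappa(\theta)y+\varepsilon(T\theta,x^+).
\end{equation}

\emph{Step 5: the measure.}
For large $j_0$, the maps $g_{j,\theta}$ satisfy \eqref{scales} on every line $u+\R\e_+$, by \eqref{nj} and the bounds on $\psi_j$. So
\[
G_\theta=\lim_{j\to\infty}g_{1,\theta}\circ\dots\circ g_{j,\theta}
\]
is a homeomorphism of $\T^2$ that preserves each line. Set
\[
Y_\theta(x)=\sum_{j\ge j_0}d_j(\theta)\psi_j(\theta,g_{j,\theta}^{-1}x),\qquad
\mathcal H(\theta,u)=\big(\theta,\ G_\theta u,\ Y_\theta(G_\theta u)\big).
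\]
For each $\theta$, at most one term of the sum is nonzero. Thus $Y_\theta$ is smooth, $|Y_\theta|\le y_0/2$ and $|\partial_+Y_\theta|\le1$. We claim that
\begin{equation}\label{conj}
f\circ\mathcal H=\mathcal H\circ(T\times A).
\end{equation}

If $\theta\notin S$, then $G_{T\theta}\circ A=A\circ G_\theta$ by \eqref{comm}, and $Y_\theta$, $Y_{T\theta}$ and $\varepsilon(T\theta,\cdot)$ vanish. So \eqref{conj} holds.

Let $\theta\in S_j$, and write $u_j(\theta,u)=(g_{j+1,\theta}\circ g_{j+2,\theta}\circ\cdots)(u)$. For $i<j$, both $g_{i,\theta}$ and $g_{i,T\theta}$ are the identity, by \eqref{nest} and \eqref{ad}. For $i>j$ we have $d_i(\theta)=0$, so $u_j(T\theta,Au)=Au_j(\theta,u)$. The point $\mathcal H(\theta,u)$ has $x=g_{j,\theta}(u_j)$ and $y=d_j(\theta)\psi_j(\theta,u_j)$. By \eqref{comm} and \eqref{local}, $x^+=g_{j,T\theta}(Au_j)$, and
\[
y^+=\big(\kappa(\theta)d_j(\theta)+\eta_j(T\theta)\big)\psi_j(T\theta,Au_j)=d_j(T\theta)\psi_j(T\theta,Au_j).
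\]
This proves \eqref{conj}.

Let $\mu=\mathcal H_*(P\times\Leb)$. The map $\mathcal H$ is Borel and injective, $T$ is ergodic with zero entropy, and $A$ is mixing. Hence $\mu$ is ergodic and $h_\mu(f)=\log\lambda$.

\emph{Step 6: exponents.}
By \eqref{conj}, $f$ permutes the curves
\[
\Gamma(\theta,u)=\mathcal H\big(\{\theta\}\times(u+\R\e_+)\big).
\]
Each is a smooth graph of slope at most $1$ over a line. Parametrize it by that line, and put
\[
J_j(\theta,u)=1+a_j(\theta)(\partial_+\psi_j)(\theta,u_j(\theta,u))\in[\tfrac12,\tfrac32].
\]
By Step~5, $f$ acts on the $x$-coordinate of the curves as $A$ if $\theta\notin S$, and as $g_{j,T\theta}\circ A\circ g_{j,\theta}^{-1}$ if $\theta\in S_j$. Also $J_j(T\theta,Au)=J_j(\theta,u)$ when $\theta\notin S_j$. Indeed, both sides equal $1$ if $\theta\in S_i$ with $i>j$; otherwise $a_j(T\theta)=a_j(\theta)$ and $u_j(T\theta,Au)=Au_j(\theta,u)$. So the derivative of $f$ along the curve at $\mathcal H(\theta,u)$ is
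\[
\lambda\prod_j\frac{J_j(T\theta,Au)}{J_j(\theta,u)}.
\]
Each factor telescopes along orbits. Let $k_n(\theta)$ be the number of indices $j$ such that $T^i\theta\in S_j$ for some $|i|\le n$. Then the derivative of $f^{\pm n}$ at any point of $\Gamma(\theta,u)$ is $\lambda^{\pm n}$, up to a factor $3^{k_n(\theta)}$. For every $l$, the number $k_n$ is at most $l$ plus the number of visits to $\bigcup_{j>l}S_j$. The measure of this union tends to $0$ as $l\to\infty$. By Birkhoff's theorem, $k_n=o(n)$ almost everywhere. Thus the exponent along the curves is $\log\lambda$, and their compact arcs contract backward at that rate.

Let $z=y-Y_\theta(x)$ be the vertical deviation from the invariant graph. Both $\varepsilon(T\theta,\cdot)$ and $Y_{T\theta}$ are $1$-Lipschitz along $\e_+$, and both vanish if $\theta\notin S$. By \eqref{local}, the deviation of the image satisfies
\begin{equation}\label{dev}
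|z^+|\le\Lambda(\theta)|z|\qquad\text{if }|z|\le y_0/2.
\end{equation}
The derivative $Df$ preserves the flag formed by the tangent line to $\Gamma$, the plane spanned by $\e_+$ and $\partial_y$, and the tangent space to the fibre over $\Theta$. The successive quotients carry the exponent $\log\lambda$, a negative exponent by \eqref{Lambda} and \eqref{dev}, the exponent $-\log\lambda$, and four zero exponents. Hence $\lambda_1=\log\lambda$ and $\lambda_2=0$. Also $\Gamma(\theta,u)\subset W^1(\mathcal H(\theta,u))$ almost everywhere.

\emph{Step 7: unstable manifolds.}
Let $p=\mathcal H(\theta,u)$ be typical, and let $p'=(\theta',x',y')$ satisfy $d(f^{-n}p,f^{-n}p')\to0$. For large $n$, the small displacement from $T^{-n}\theta$ to $T^{-n}\theta'$ has a $\sigma$-component that does not depend on $n$. This component must be zero. Since $v$ has no zero on the line through a typical $\theta$, we get $\theta'=\phi^\tau\theta$ for some $\tau$. Along a subsequence with $T^{-n}\theta\to\theta$, the points $T^{-n}\theta'$ tend both to $\phi^\tau\theta$ and to $\theta$. So $\theta'=\theta$.

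The deviations $z_n$ of $f^{-n}p'$ tend to zero, because the functions $Y_\theta$ are uniformly Lipschitz. For fixed large $l$ and all $n>l$, \eqref{dev} gives
\[
|z_l|\le|z_n|\prod_{l<i\le n}\Lambda(T^{-i}\theta).
\]
The right side tends to $0$ by \eqref{Lambda} and Birkhoff's theorem. Hence $p'=\mathcal H(\theta,u')$ for some $u'$. For large $j_0$, every $G_\theta$ is as close to the identity as we wish. So $A^{-n}u$ and $A^{-n}u'$ eventually stay within a small fixed distance, which forces $u'\in u+\R\e_+$. This proves (1), with $W^1(p)=\Gamma(\theta,u)$.

\emph{Step 8: conditional measures.}
Take the product of the partition of $\Theta$ into points with an increasing partition subordinate to the unstable lines of $A$. Its image $\xi$ under $\mathcal H$ is increasing and subordinate to $W^1$, and $H_\mu(\xi\mid f\xi)=\log\lambda$. This proves (2).

In the $x$-coordinate, the conditional measures are the images under $G_\theta$ of normalized length. By \eqref{active}, the set of $\theta$ with $a_j(\theta)=\frac12$ for infinitely many $j$ has positive measure. It is $T$-invariant, since $a_j(T\theta)=a_j(\theta)$ for all but at most one $j$. So it has full measure. Along a line, $\partial_+\psi_j$ is a cosine of fixed amplitude and of period at most $C\lambda^{-2n_j}$, which is much smaller than $2^{-n_j}$. Lemma~\ref{riesz} therefore applies with $s_j=c\,a_j(\theta)^2$. This proves (3).
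\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{ABC} F. Abdenur, C. Bonatti and S. Crovisier, Nonuniform hyperbolicity for $C^1$-generic diffeomorphisms, \emph{Israel J. Math.} 183 (2011).

\bibitem{AK} D. V. Anosov and A. B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, \emph{Trans. Moscow Math. Soc.} 23 (1970).

\bibitem{Bochi} J. Bochi, Genericity of zero Lyapunov exponents, \emph{Ergodic Theory Dynam. Systems} 22 (2002).

\bibitem{BCS} C. Bonatti, S. Crovisier and K. Shinohara, The $C^{1+\alpha}$ hypothesis in Pesin theory revisited, \emph{J. Mod. Dyn.} 7 (2013).

\bibitem{Bou} H. Boukhecham, Existence of SRB measures for hyperbolic maps with weak regularity, arXiv:2205.15590.

\bibitem{Brown} A. Brown, Smoothness of stable holonomies inside center-stable manifolds, \emph{Ergodic Theory Dynam. Systems} 42 (2022).

\bibitem{CYZ} S. Crovisier, D. Yang and J. Zhang, Empirical measures of partially hyperbolic attractors, \emph{Comm. Math. Phys.} 375 (2020); arXiv:1811.12472.

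\bibitem{DGT} N. Ding, S. Gan and Y. Tong, SRB measures for $C^{1+\mathrm{Dini}}$ diffeomorphisms, arXiv:2607.13530.

\bibitem{EFMV} A. C. D. van Enter, R. Fern\'andez, M. Makhmudov and E. Verbitskiy, On an extension of a theorem by Ruelle to long-range potentials, arXiv:2404.07326.

\bibitem{FJ} A. Fan and Y. Jiang, On Ruelle--Perron--Frobenius operators. I. Ruelle theorem, \emph{Comm. Math. Phys.} 223 (2001).

\bibitem{GTY} S. Gan, Y. Tong and J. Yang, Ledrappier--Young entropy formula for $C^1$ diffeomorphisms with dominated splitting. Part 1: Unstable entropy formula and invariance principle, arXiv:2509.16981.

\bibitem{GS} P. G\'ora and B. Schmitt, Un exemple de transformation dilatante et $C^1$ par morceaux de l'intervalle, sans probabilit\'e absolument continue invariante, \emph{Ergodic Theory Dynam. Systems} 9 (1989).

\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

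\bibitem{JO} A. Johansson and A. \"Oberg, Square summability of variations of $g$-functions and uniqueness of $g$-measures, \emph{Math. Res. Lett.} 10 (2003).

\bibitem{JOP} A. Johansson, A. \"Oberg and M. Pollicott, Continuous eigenfunctions of the transfer operator for Dyson models, arXiv:2304.04202.

\bibitem{LS} F. Ledrappier and J.-M. Strelcyn, A proof of the estimation from below in Pesin's entropy formula, \emph{Ergodic Theory Dynam. Systems} 2 (1982).

\bibitem{LY} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms, Parts I and II, \emph{Ann. of Math.} 122 (1985).

\bibitem{Oun} H. Ounesli, On the existence of invariant absolutely continuous probability measures for $C^1$ expanding maps of the circle, arXiv:2302.05339.

\bibitem{Pugh} C. Pugh, The $C^{1+\alpha}$ hypothesis in Pesin theory, \emph{Publ. Math. IH\'ES} 59 (1984).

\bibitem{Quas} A. Quas, Most expanding maps have no absolutely continuous invariant measure, \emph{Studia Math.} 134 (1999).

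\bibitem{Schmidt} W. M. Schmidt, \emph{Diophantine Approximation}, Lecture Notes in Math. 785, Springer, 1980.

\bibitem{Tong} Y. Tong, Ledrappier--Young entropy formula for $C^1$ diffeomorphisms with dominated splitting. Part 3: Full formula with arbitrary multiplicities, arXiv:2610.31086.

\bibitem{WWZ} X. Wang, L. Wang and Y. Zhu, Formula of entropy along unstable foliations for $C^1$ diffeomorphisms with dominated splitting, \emph{Discrete Contin. Dyn. Syst.} 38 (2018); arXiv:1711.02851.

\bibitem{Zyg} A. Zygmund, \emph{Trigonometric Series}, Vol. I, Cambridge University Press, 1959.

\end{thebibliography}}

\end{document}
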